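\documentclass{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\let\sma\wedge
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\bN}{\mathbb{N}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\Fin}{\mathcal{F}}
\newcommand{\fil}{\mathrm{fil}}
\newcommand{\un}{\mathrm{un}}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\map}{map}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\id}{id}
\newcommand{\term}[1]{\textit{#1}}

\numberwithin{equation}{section}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{prop}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\newtheorem{cons}[equation]{Construction}
\newtheorem{notn}[equation]{Notation}
\newtheorem{conv}[equation]{Convention}
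\newtheorem{ter}[equation]{Terminology}

\begin{document}

\title{A linear bound for the root invariant}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the root invariant of a nonzero element of the $d$-stem,
$d>0$, lies in a stem bounded linearly in $d$.  At the prime $2$ the
bound is $6d+4$, and asymptotically it is $4d+o(d)$.  This establishes
the Bredon--L\"offler conjecture, which predicts $3d$, up to the value
of the constant.  At a general prime $p$ the asymptotic constant is
$p+1+1/(p-1)$, and for $p\geq 5$ no constant below $p+1$ is possible.
The proof adapts the Blumberg--Hill--Mandell approach to norms for
compact Lie groups: we filter the sphere spectrum by configurations in
a representation and compute fixed points as configurations in the
orbit space.
\end{abstract}

\maketitle

\section*{Introduction}

Mahowald's root invariant assigns to a nonzero element $\alpha$ of the
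$p$-local stable stem $\pi_{d}\bS$ a coset $R(\alpha)$ in another stem,
whose dimension we write as $|R(\alpha)|$.  It tends to turn simple
elements into complicated ones.  At the prime $2$ it takes $2$ to
$\eta$, $\eta$ to $\nu$, and $\nu$ to $\sigma$, and for $p\geq 5$ it
takes the alpha family to the beta family~\cite{MR}.  The root
invariant exists because of the Segal conjecture for the cyclic group
$C_{p}$, proved by Lin and Gunawardena~\cite{Lin,AGM}.  That theorem
says that $|R(\alpha)|$ is finite, but gives no estimate for it.

The problem of finding an estimate goes back to Bredon's work on
equivariant stems~\cite{Bredon}.  For $p=2$, Bredon and
Jones~\cite{Jones} showed that $|R(\alpha)|\geq 2d$, and
Landweber~\cite{Landweber} settled the case $d=0$.  The
Bredon--L\"offler conjecture, in the equivalent form given by Mahowald
and Ravenel, asserts that $|R(\alpha)|\leq 3d$ for $d>0$;
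see~\cite{BG}.  The evidence is mostly computational.  Bruner and
Greenlees~\cite{BG} checked the analogue for $\Ext$ over the Steenrod
algebra in a range, and Bruner~\cite{Bruner} proved a weak form of that
analogue, with a bound quadratic in $d$.  To our knowledge no linear
bound has been proved at any prime.  We prove the following.

\begin{main}\label{main:explicit}
Let $d>0$ and let $\alpha\in\pi_{d}\bS$ be nonzero, of Adams filtration
$s$.  Then
\[
|R(\alpha)|\;\leq\; \frac{p^{2}}{p-1}\,d+2ps-2
\;\leq\; \frac{p(p+1)}{p-1}\,d+4 .
\]
\end{main}

\begin{main}\label{main:asymptotic}
For every prime $p$ and every $\delta>0$ there is a constant $c$ such
that
\[
|R(\alpha)|\;\leq\;\Bigl(p+1+\frac{1}{p-1}+\delta\Bigr)d+c
\]
for all $d>0$ and all nonzero $\alpha\in\pi_{d}\bS$.
\end{main}

At the prime $2$ we get $2d\leq |R(\alpha)|\leq 6d+4$, which settles
the order of growth.  In equivariant terms, a stable $C_{2}$-map
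$S^{d}\sma S^{U}\to S^{0}$, where $d>0$ and $U$ is a sum of more than
$5d+4$ sign representations, is $2$-locally null on fixed points
(Corollary~\ref{cor:equivariant}).  For $p\geq 5$, the formula
$\beta_{t}\in R(\alpha_{t})$ of~\cite{MR} and
Theorem~\ref{main:asymptotic} give
\[
p+1\;\leq\;\limsup_{d\to\infty}\;
\max_{0\neq\alpha\in\pi_{d}\bS}\frac{|R(\alpha)|}{d}
\;\leq\; p+1+\frac{1}{p-1}.
\]
We do not obtain the constant $3$ at the prime $2$, so the
Bredon--L\"offler conjecture in its sharp form is not proved here.

The method comes from the construction of norms for compact Lie groups
by Blumberg, Hill, and Mandell~\cite{BHM}.  They view a framed little
disks algebra as an equivariant algebra over the little disks in a
representation, and they obtain group actions on its factorization
homology from symmetries of the manifold.  They then study fixed points
by filtering by the number of points.  The layers are configuration
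spaces, and an invariant configuration is a configuration in the orbit
space.

We apply this to the free $E_{3}$-algebra, with $C_{p}$ rotating
$\bR^{3}$ about an axis.  Sending the generator to $p\in\pi_{0}\bS$
produces a filtration of the sphere spectrum.  The group acts trivially
on the sphere but not on the filtration, whose $w$th layer is the mod
$p$ homology of the space of $w$-point configurations in the
representation.  This layer vanishes above degree $2w-2$, which relates
the filtration to the Postnikov tower.  Passage to the orbit space,
again a copy of $\bR^{3}$, maps the fixed points of the filtration back
to the filtration itself and divides $w$ by at most $p$.  The main step
is to extend this map over the Tate construction.  The obstruction is
controlled by the bottom layer, where the free orbits contribute the
norm for the circle group, $THH(\bF_{p})$.

The cardinality filtration on factorization homology is due to Ayala
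and Francis~\cite{AF2}.  The non-equivariant filtration of the sphere
used here is a direct by-product of the Hopkins--Mahowald theorem, and
we do not claim it as new; the relationship between triple loop spaces
and the Adams spectral sequence is the subject of~\cite{MRS}.  Our
calculation of the bottom layer is a form of the equivariant
Hopkins--Mahowald theorem of Behrens--Wilson~\cite{BW} and
Hahn--Wilson~\cite{HW}, and we include a proof for the model we use.

Sections~\ref{sec:root} and~\ref{sec:sphere} are preparatory.
Sections~\ref{sec:rep} and~\ref{sec:factor} bound the root invariant in
terms of the filtration, and Section~\ref{sec:adams} bounds the
filtration in terms of the stem.  None of the conjectural statements
in~\cite{BHM} are used.

\section{The root invariant and the Tate construction}\label{sec:root}

In this section we recall the definition of the root invariant and
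reduce upper bounds for it to a statement about Postnikov sections of
the sphere.

\begin{conv}
We fix a prime $p$ and write $G=C_{p}$.  All spectra are $p$-local,
$\bS$ is the $p$-local sphere, and $H=H\bF_{p}$.  Homology has
coefficients in $\bF_{p}$.  We work in $\infty$-categories, and a
spectrum with $G$-action is a functor from $BG$ to spectra.  A spectrum
is \term{$c$-connective}, for a real number $c$, if its homotopy groups
vanish in degrees less than $c$.
\end{conv}

The Tate construction $(-)^{tG}$ is exact and vanishes on induced
objects.  It is lax symmetric monoidal, as is the transformation
$(-)^{hG}\to(-)^{tG}$ \cite[I.3.1]{NS}.  Let $L_{-n}$ be the stunted
lens spectrum with one cell in each dimension $\geq -n$.  For a
spectrum $E$ with trivial action there is a natural equivalence
\cite[\S16]{GM}
\[
E^{tG}\simeq\lim\nolimits_{n}\,\Sigma L_{-n}\sma E .
\]
The unit of $\bS^{tG}$ therefore gives maps $\bS\to\Sigma L_{-n}$.

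\begin{defn}
For nonzero $\alpha\in\pi_{d}\bS$, let $n$ be least such that $\alpha$
has nonzero image in $\pi_{d}\Sigma L_{-n}$.  The \term{root invariant}
$R(\alpha)\subset\pi_{d+n-1}\bS$ is the set of lifts of this image to
the bottom cell, and $|R(\alpha)|=d+n-1$.
\end{defn}

For odd $p$, the definition in~\cite{MR} uses the summand of $L_{-n}$
belonging to $B\Sigma_{p}$.  The unit factors through this summand, so
the stem is the same.

\begin{prop}\label{prop:postnikov}
Suppose that $\alpha\in\pi_{d}\bS$ has nonzero image in
$\pi_{d}(\tau_{\leq D}\bS)^{tG}$.
\begin{enumerate}
\item We have $|R(\alpha)|\leq D$.
\item Let $U$ be a real representation of $G$ with $U^{G}=0$.  If
$\alpha$ is the map on geometric fixed points of a stable $G$-map
$S^{d}\sma S^{U}\to S^{0}$, then $d+\dim U\leq D$.
\end{enumerate}
\end{prop}

\begin{proof}
The fiber of
$(\tau_{\leq D}\bS)^{tG}\to\Sigma L_{-n}\sma\tau_{\leq D}\bS$ is a
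limit of smash products of $\tau_{\leq D}\bS$ with finite spectra of
dimension at most $-n$.  Its homotopy groups vanish above degree $D-n$.
For $n=D-d+1$ the map is therefore injective on $\pi_{d}$, and $\alpha$
is nonzero in $\pi_{d}\Sigma L_{-n}$.  This proves~(1).

In~(2), the image of $\alpha$ factors through the Tate construction on
the composite $S^{d}\sma S^{U}\to\bS\to\tau_{\leq D}\bS$.  If
$d+\dim U>D$, this composite is null as a map of spectra with
$G$-action, by connectivity.
\end{proof}

\section{The cardinality filtration of the sphere}\label{sec:sphere}

This section constructs a filtration of $\bS$ from any monoid of
configurations and describes its layers for configurations in
$\bR^{3}$.  The group $G$ plays no role yet.

\begin{notn}
A \term{filtered spectrum} $M$ is a diagram
$\dotsb\to M^{j+1}\to M^{j}\to\dotsb$ indexed on $\bZ$.  We use Day
convolution for filtered and for graded spectra.  The associated graded
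functor, $\gr^{j}M=M^{j}/M^{j+1}$, is symmetric monoidal and preserves
colimits.  We refer to the grading as \term{weight}.

For a graded spectrum $E$ in weights $\geq 0$, define the filtered
spectrum $E^{\fil}$ by $(E^{\fil})^{j}=\bigvee_{w\geq j}E_{w}$, and let
$E^{\un}=\bigvee_{w}E_{w}$.  An ordinary spectrum is regarded as graded
in weight $0$, and so as filtered.  There is a symmetric monoidal
natural map $E^{\un}\to E^{\fil}$.  When a graded spectrum is smashed
with or acts on a filtered spectrum, we apply $(-)^{\fil}$ without
writing it.
\end{notn}

Let $\Fin$ be the groupoid of finite sets under disjoint union, the
free $E_{\infty}$-space on a point.  Let
\[
\chi,\epsilon\colon\Sigma^{\infty}_{+}\Fin\longrightarrow\bS
\]
be the $E_{\infty}$-ring maps that send the generator to $p$ and to
$0$, respectively.  The map $\epsilon$ is the projection to the summand
of the empty set.  The map $\chi$ sends $S$ to the class in
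$\Omega^{\infty}\bS$ of the finite set $\Map(S,\{1,\dotsc,p\})$.  Since
$p=0$ in $\pi_{0}H$, the two maps become homotopic as $E_{\infty}$-ring
maps to $H$.

\begin{defn}
A \term{weighted monoid} is an $E_{1}$-space $X$ with $E_{1}$-maps
$X\to\bN$ (the \term{weight}) and $X\to\Fin$ (the \term{underlying
set}).  We require that the weight $0$ part be contractible and consist
exactly of the points with empty underlying set.  A map of weighted
monoids is an $E_{1}$-map over $\Fin$ that does not decrease weight.
We write $\bS[X]$ for the graded ring spectrum with
$\bS[X]_{w}=\Sigma^{\infty}_{+}X_{w}$.
\end{defn}

\begin{cons}\label{cons:F}
Let $X$ be a weighted monoid.  Write $\bS_{\chi}$ for $\bS$ with the
right action of $\bS[X]^{\un}$ through $\chi$.  An undecorated $\bS$
has the action through $\epsilon$.  Define
\[
F(X)=\bS_{\chi}\sma_{\bS[X]^{\un}}\bS[X]^{\fil},
\qquad
A(X)=\bS_{\chi}\sma_{\bS[X]^{\un}}\bS .
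\]
Then $F(X)$ is a filtered right $\bS[X]$-module, natural in $X$, with
$F(X)^{j}\simeq\bS$ for $j\leq 0$.  On associated graded objects the
map $\bS[X]^{\un}\to\bS[X]^{\fil}$ has source concentrated in weight
$0$, and so it factors through $\epsilon$.  It follows that
$\gr^{0}F(X)\simeq A(X)$ and that the action map is an equivalence
\begin{equation}\label{eq:gr}
A(X)\sma\bS[X]\xrightarrow{\ \simeq\ }\gr F(X).
\end{equation}
The functor $A$ takes products to smash products and preserves sifted
colimits along weight-preserving maps.
\end{cons}

For a manifold $M$, let $B(M)=\coprod_{w}B_{w}(M)$ be the space of
finite subsets of $M$, with $B_{w}(M)$ the unordered configuration
space of $w$ points.  Put $B=B((0,1)^{3})$.  This is the free
$E_{3}$-space on a point.  It is a weighted monoid under stacking in
the last coordinate, with weight the cardinality.

\begin{prop}\label{prop:HM}
There is an equivalence $A(B)\simeq H$.
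\end{prop}

\begin{proof}
The ring $\bS[B]^{\un}$ is the free $E_{3}$-algebra on a class $x$ of
degree $0$.  After precomposition with the automorphism $x\mapsto 1-x$,
the maps $\chi$ and $\epsilon$ send $x$ to $1-p$ and to $1$.  The first
is then adjoint to an $E_{3}$-map $B\to GL_{1}\bS$, and the second is
induced by $B\to *$.  The classifying space of $B$ is
$\Omega^{2}S^{3}$.  So $A(B)$ is the Thom spectrum of the double loop
map $\Omega^{2}S^{3}\to BGL_{1}\bS$ that restricts to $1-p$ on $S^{1}$.
This Thom spectrum is $H$ by the theorem of Mahowald~\cite{Mahowald}
for $p=2$ and of Hopkins for odd $p$; see~\cite{BCS}.
\end{proof}

\begin{defn}
Write $P=\bS[B]$ and $F=F(B)$, so that $F^{0}\simeq\bS$ and
$\gr^{w}F\simeq H\sma (B_{w})_{+}$.  The \term{weight} of
$\alpha\in\pi_{d}\bS$ is the supremum of the integers $w$ such that
$\alpha$ lifts to $\pi_{d}F^{w}$.
\end{defn}

Since $\bS/F^{1}\simeq H$, every element of a positive stem has weight
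at least $1$.

We will need the homology of free algebras.  We use the lower-indexed
Dyer--Lashof operations $Q_{i}$, which send degree $n$ to degree
$pn+i(p-1)$ and multiply weight by $p$.

\begin{thm}[Cohen {\cite[III]{CLM}}]\label{thm:cohen}\
\begin{enumerate}
\item For $p=2$, $H_{*}P$ is polynomial on the classes
$Q_{1}^{j}Q_{2}^{i}x$ with $i,j\geq 0$.  For odd $p$, it is free graded
commutative on the classes $Q_{2}^{i}x$ $(i\geq 0)$,
$Q_{1}^{j}\beta Q_{2}^{i}x$ $(i\geq 1,\ j\geq 0)$, and
$\beta Q_{1}^{j}\beta Q_{2}^{i}x$ $(i,j\geq 1)$.
\item Consider the free $E_{2}$-algebra on a class $y$ of odd degree.
For $p=2$, its homology is polynomial on the classes $Q_{1}^{j}y$ with
$j\geq 0$.  For odd $p$, it is free graded commutative on the classes
$Q_{1}^{j}y$ $(j\geq 0)$ and $\beta Q_{1}^{j}y$ $(j\geq 1)$.
\end{enumerate}
\end{thm}

Each generator in~(1) of weight $w$ has degree at most $2w-2$.  Hence
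\begin{equation}\label{eq:dim}
H_{n}(B_{w})=0\qquad\text{for }w\geq 1\text{ and }n>2w-2 .
\end{equation}

\section{Configurations in a representation}\label{sec:rep}

We now let $G$ rotate $\bR^{3}$ and construct two maps out of the
filtration associated to the invariant configurations.  One goes to the
Tate construction and the other to the filtration associated to the
orbit space.  Both must be linear for two commuting actions, and we
begin with terminology for keeping track of these.

\begin{ter}\label{ter:pair}
A \term{pair} (of spaces, spectra, or filtered or graded spectra)
consists of an $E_{1}$-algebra and a left module over it.  Pairs form a
symmetric monoidal $\infty$-category in which products and sifted
colimits are computed in each entry \cite[\S\S3.2.3--3.2.4]{HA}.  In an
$E_{1}$-algebra $(Y,X)$ in pairs, we call the multiplications on $Y$
and $X$ coming from this outer $E_{1}$-structure \term{vertical}.  A
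relative tensor product over $(Y,X)$ is again a pair, and it is
computed in each entry using the vertical multiplications.  If
$(\Lambda,M)$ is a right module over $(Y,X)$, then restriction along
$(\mathbf{1},X)\to(Y,X)$ makes $M$ a $\Lambda$-$X$-bimodule.
\end{ter}

\begin{cons}\label{cons:pairs}
Let
\[
V=\{(z,t)\in\bC\times\bR \mid |z|<1,\ 0<t<1\},
\]
with $G$ acting on $z$ through the $p$th roots of unity.  Let
$\square=(0,1)^{2}$, with coordinates $(r,t)$.  Polar coordinates
identify the complement of the axis $z=0$ with $S^{1}\times\square$.
Choose $J\subset S^{1}$ to be a union of $p$ disjoint open arcs
permuted by $G$, and put
\[
Y=B(J\times\square),\qquad X=B(V),\qquad Z=B(V/G).
\]
From now on $X$, $Y$, and $Z$ denote these spaces.

A rectilinear embedding $(r,t)\mapsto(ar+b,a't+b')$ of $\square$ in
itself induces an equivariant open embedding
$J\times\square\to J\times\square\subset V$.  When $b=0$ it also
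induces an equivariant open embedding $V\to V$.  Families of such
embeddings with disjoint images act on configurations, so $(Y,X)$ is an
algebra in $G$-spaces over the rectilinear Swiss cheese operad.  The
operations in the $r$ coordinate make $(Y,X)$ a pair.  Those in the $t$
coordinate interchange with them and make $(Y,X)$ an $E_{1}$-algebra in
pairs.

We get a second $E_{1}$-algebra in pairs, $(Y^{G},X^{G})$, by taking
fixed points.  We get a third, $(Y^{G},Z)$, by making the same
construction in $V/G$ and identifying $Y^{G}$ with
$B(J/G\times\square)$.  For a configuration $S$ we take the following
weights and underlying sets.
\[
\begin{array}{c|ccc}
 & S\in Y\text{ or }X & S\in Y^{G}\text{ or }X^{G} & S\in Z\\ \hline
\text{weight} & |S| & |S| & p\,|S|\\
\text{underlying set} & S & S/G & S
\end{array}
\]
In each case the underlying set defines a map to $(\Fin,\Fin)$ of
$E_{1}$-algebras in pairs.  For $(Y,X)$ it classifies an equivariant
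covering space, so it is a map of objects with $G$-action, the action
on $\Fin$ being trivial.
\end{cons}

The number of points of an invariant configuration that lie on the axis
is locally constant, so $S\mapsto S/G$ is a continuous map
$X^{G}\to Z$.  It does not decrease weight, and it defines a map
$(Y^{G},X^{G})\to(Y^{G},Z)$ of $E_{1}$-algebras in pairs.  The
composite
\begin{equation}\label{eq:unit}
Y^{G}\longrightarrow X^{G}\longrightarrow Z
\end{equation}
is induced by the inclusion of a sector in a disk.  It is therefore a
weight-preserving equivalence of weighted monoids.  Both $Y^{G}$ and
$Z$ are equivalent to $B$ with its weights multiplied by $p$, which
gives
\begin{equation}\label{eq:stretch}
F(Z)^{0}/F(Z)^{pw+1}\simeq\bS/F^{w+1}.
\end{equation}

\begin{notn}
Write $\Lambda=F(Y^{G})$ and $\Gamma=\bS[X^{G}]$.
\end{notn}

Carrying out Construction~\ref{cons:F} in pairs makes $\Lambda$ a
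filtered $E_{1}$-algebra and makes
\[
q\colon F(X^{G})\longrightarrow F(Z)
\]
a map of $\Lambda$-$\Gamma$-bimodules.  The
equivalence~\eqref{eq:gr} also holds in pairs.  In particular,
Proposition~\ref{prop:HM} gives an equivalence of graded algebras
$\gr\Lambda\simeq H\sma\bS[Y^{G}]$.

To construct the map to the Tate construction we have to compare the
two choices of underlying set for an invariant configuration.  The
homotopy fixed point space $\Fin^{hG}$ is the groupoid of finite
$G$-sets.

\begin{prop}\label{prop:frobenius}
The composites
\begin{gather*}
\Sigma^{\infty}_{+}(\Fin^{hG})\longrightarrow
(\Sigma^{\infty}_{+}\Fin)^{tG}\xrightarrow{\ \chi^{tG}\ }\bS^{tG},\\
\Sigma^{\infty}_{+}(\Fin^{hG})\xrightarrow{\ S\mapsto S/G\ }
\Sigma^{\infty}_{+}\Fin\xrightarrow{\ \chi\ }\bS\longrightarrow\bS^{tG}
\end{gather*}
are homotopic as maps of $E_{\infty}$-rings.
\end{prop}

\begin{proof}
The $E_{\infty}$-space $\Fin^{hG}$ is free on the groupoid
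$*\amalg BG$ of transitive $G$-sets, so it suffices to compare the two
maps there.  The second is constant at $p$.  The first sends an orbit
$S$ to the class of the $G$-set $\Map(S,\{1,\dotsc,p\})$.  Naturally in
$S$, this is the disjoint union of the $p$ constant maps and a free
$G$-set.  The map from the groupoid of finite free $G$-sets to
$\Omega^{\infty}\bS^{hG}$ factors through the norm map
$\bS_{hG}\to\bS^{hG}$, so it becomes null in $\bS^{tG}$.
\end{proof}

\begin{cons}
Apply $(-)^{tG}$ to filtered and graded spectra levelwise, and to pairs
in each entry.  Inclusion of fixed points gives a lax symmetric
monoidal transformation
$\Sigma^{\infty}_{+}(T^{G})\to(\Sigma^{\infty}_{+}T)^{tG}$ for
$G$-spaces $T$.  Together with Proposition~\ref{prop:frobenius}, it
defines the first map in the composite
\[
\phi\colon F(X^{G})\longrightarrow
(\bS_{\chi})^{tG}\sma_{(\bS[X]^{\un})^{tG}}(\bS[X]^{\fil})^{tG}
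\longrightarrow F(X)^{tG}.
\]
The second map comes from the lax monoidal structure of $(-)^{tG}$.
The same formula in pairs defines a map
\[
(\Lambda,F(X^{G}))\longrightarrow(F(Y)^{tG},F(X)^{tG})
\]
of right modules over $(\bS[Y^{G}],\Gamma)$.  By
Terminology~\ref{ter:pair}, $\phi$ is a map of
$\Lambda$-$\Gamma$-bimodules.  Let
$\phi_{0}\colon A(X^{G})\to A(X)^{tG}$ be the map of $H$-modules
$\gr^{0}\phi$.
\end{cons}

Both $\phi$ and $q$ preserve units.  In filtration $0$, the map $\phi$
is therefore the unit $\bS\to\bS^{tG}$, and $q$ is the identity of
$\bS$.

\begin{prop}\label{prop:grphi}
The action map $A(X)^{tG}\sma\Gamma\to\gr F(X)^{tG}$ is an equivalence.
It identifies $\gr\phi$ with $\phi_{0}\sma\id_{\Gamma}$ as a map of
bimodules, where $\gr\Lambda\simeq H\sma\bS[Y^{G}]$ acts factor by
factor.
\end{prop}

\begin{proof}
By~\eqref{eq:gr} and exactness of the Tate construction, the action map
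in weight $w$ is the natural map
\[
A(X)^{tG}\sma (X_{w}^{G})_{+}\longrightarrow
(A(X)\sma (X_{w})_{+})^{tG}.
\]
The configuration space $X_{w}$ has the homotopy type of a finite
$G$-CW complex.  The map is an equivalence because the fixed subcomplex
is finite and the remaining cells are free.

A graded right module over $(\bS[Y^{G}],\Gamma)$ in pairs receives a
natural map from the free module on its weight $0$ part.  The second
statement is the naturality of this map with respect to $\gr\phi$.
\end{proof}

\section{The factorization theorem}\label{sec:factor}

The goal of this section is the following quantitative form of the
injectivity of $\pi_{*}\bS\to\pi_{*}\bS^{tG}$.

\begin{thm}\label{thm:factor}
For every $w\geq 1$, the map $\bS\to\bS/F^{w+1}$ factors up to homotopy
through the unit map $\bS\to(\tau_{\leq 2pw-2}\bS)^{tG}$.
\end{thm}

\begin{cor}\label{cor:weight}
If $\alpha\in\pi_{d}\bS$ has finite weight $w\geq 1$, then its image in
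$\pi_{d}(\tau_{\leq 2pw-2}\bS)^{tG}$ is nonzero, and
$|R(\alpha)|\leq 2pw-2$.
\end{cor}

The corollary follows from the theorem and
Proposition~\ref{prop:postnikov}.  To prove the theorem, we show that
the truncations of $q$ extend over $\phi$.  The first two propositions
analyze $\phi_{0}$.

\begin{prop}\label{prop:THH}
There is an equivalence $A(X^{G})\simeq\bS/p\sma THH(\bF_{p})$.  In
particular, $\pi_{n}A(X^{G})$ is $\bF_{p}$ for $n\geq 0$ and is zero
for $n<0$.
\end{prop}

\begin{proof}
An invariant configuration consists of a configuration on the axis and
a configuration of free orbits.  Since $A$ depends only on the map to
$\Fin$ and takes products to smash products,
\[
A(X^{G})\simeq A(B((0,1)))\sma A(B(S^{1}/G\times\square)).
\]
The ring $\Sigma^{\infty}_{+}B((0,1))$ is the free $E_{1}$-algebra on a
class of degree $0$, so the first factor is $\bS/p$.

For an oriented $1$-manifold $M$, the space $B(M\times\square)$ is the
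factorization homology over $M$ of $B$, regarded as an $E_{1}$-algebra
in its first coordinate.  That is, it is the colimit of the spaces
$B(M'\times\square)$ over the sifted $\infty$-category of embeddings
$M'\to M$ of finite disjoint unions of intervals; see
\cite[\S\S3,5]{AF1} and \cite[\S5.5]{HA}.  This is a colimit of
weighted monoids.  As $A$ is symmetric monoidal and preserves sifted
colimits, the second factor is $\int_{S^{1}}A(B)$.  By
Proposition~\ref{prop:HM} this is $THH(\bF_{p})$, the underlying
spectrum of the norm $N_{e}^{S^{1}}H$.  B\"okstedt's theorem says that
$\pi_{*}THH(\bF_{p})$ is a polynomial algebra over $\bF_{p}$ on a class
of degree $2$; see~\cite{BCS} or \cite[IV.4]{NS}.
\end{proof}

\begin{prop}\label{prop:bottom}
The map $\phi_{0}$ is an isomorphism on $\pi_{n}$ for $n\geq 0$.
\end{prop}

\begin{proof}
Non-equivariantly $X\simeq B$, so $A(X)\simeq H$.  The $G$-action on
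$A(X)$ is trivial, since the automorphism space of $H$ is the discrete
group $\bF_{p}^{\times}$.  Thus $\pi_{n}A(X)^{tG}\cong\bF_{p}$ for
every $n$, and $\phi_{0}(1)\neq 0$.  By Proposition~\ref{prop:THH} it
suffices to prove that $\phi_{0}$ is injective on homotopy groups.  Its
source and target are $H$-modules, so their Hurewicz maps are
injective.  Hence $\phi_{0}(1)$ is nonzero in homology, and it suffices
to prove injectivity on homology.

We do this with natural operations.  Let $H(w)$ denote $H$ in weight
$w\geq 0$, with $\Gamma$ acting through $\epsilon$.  Let $M$ be a
filtered right $\Gamma$-module for which the action map
$\gr^{0}M\sma\Gamma\to\gr M$ is an equivalence.  Then
$M\sma_{\Gamma}H(w)$ has associated graded $\gr^{0}M\sma H$,
concentrated in weight $w$.  For $j>w$, the quotient of its $0$th stage
by its $j$th stage is therefore naturally $\gr^{0}M\sma H$.  So a map
\[
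\theta\colon H(0)\longrightarrow\Sigma^{n}H(w)
\]
of graded left $H\sma\Gamma$-modules induces an operation
$\theta_{*}\colon H_{n}(\gr^{0}M)\to H_{0}(\gr^{0}M)$, natural in $M$.
By~\eqref{eq:gr} and Proposition~\ref{prop:grphi}, these operations are
defined on the source and target of $\phi_{0}$ and commute with it.

For $M=F(X^{G})$, the operation $\theta_{*}$ is obtained by applying
$\bS_{\chi}\sma_{\Gamma^{\un}}(-)$ to $\theta$.  On
$H\sma\Gamma$-modules this functor is equivalent to
$H\sma_{H\sma\Gamma}(-)$ with the weights forgotten, because $\chi$ and
$\epsilon$ agree as maps to $H$.  In particular
\[
H_{n}A(X^{G})\cong
\bigoplus\nolimits_{w}\pi_{n}(H\sma_{H\sma\Gamma}H)_{w}.
\]
By the adjunction between extension and restriction of scalars, the
maps $\theta$ correspond to the linear functionals on the $w$th
summand.  The functional corresponding to $\theta$ is $\theta_{*}$,
with values in $H_{0}A(X^{G})=\bF_{p}$.  So for any nonzero
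$z\in H_{n}A(X^{G})$ there is a $\theta$ with $\theta_{*}z=1$.  Then
$\theta_{*}\phi_{0}(z)=\phi_{0}(1)\neq 0$, and hence
$\phi_{0}(z)\neq 0$.
\end{proof}

\begin{prop}\label{prop:extend}
For every $j\geq 1$, the map
\[
q\colon F(X^{G})^{0}/F(X^{G})^{j}\longrightarrow F(Z)^{0}/F(Z)^{j}
\]
factors up to homotopy through the map $\phi$ to
$(F(X)^{0}/F(X)^{j})^{tG}$.
\end{prop}

\begin{proof}
Let $K$ be the fiber of $\phi$, a $\Lambda$-$\Gamma$-bimodule, and let
$K_{0}$ be the fiber of $\phi_{0}$.  By
Proposition~\ref{prop:bottom}, $K_{0}$ is an $H$-module with homotopy
only in negative degrees.  By Proposition~\ref{prop:grphi},
$\gr K\simeq K_{0}\sma\Gamma$.

Let $\bS[Z]_{<j}$ be the quotient of the graded module $\bS[Z]$ by its
part in weights $\geq j$, and define filtered left $\Lambda$-modules
\[
K'=K\sma_{\Gamma^{\fil}}\bS[Z]^{\fil},\qquad
W=F(Z)\sma_{\bS[Z]}\bS[Z]_{<j}.
\]
Then $W^{0}=F(Z)^{0}/F(Z)^{j}$ and $W^{i}=0$ for $i\geq j$, and each
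$\gr^{i}W$ is connective.  Since $q$ is a map of bimodules, the
composite $K\to F(X^{G})\to F(Z)\to W$ factors through a
$\Lambda$-module map $K'\to W$.  We claim that every such map is null.

We have
\[
\gr K'\simeq K_{0}\sma(\Gamma\sma_{\Gamma}\bS[Z]).
\]
The second factor is free of rank one over $\bS[Y^{G}]$, because
\eqref{eq:unit} is a weight-preserving equivalence.  Therefore
\[
\gr K'\simeq\gr\Lambda\sma_{H}K_{0}
\]
as a left $\gr\Lambda$-module.  Let $W\langle i\rangle$ be the shift of
$W$ with $W\langle i\rangle^{k}=W^{i+k}$.  The cofiber of
$W\langle i+1\rangle\to W\langle i\rangle$ is the value on
$\gr W\langle i\rangle$ of the right adjoint of $\gr$.  This gives
fiber sequences of mapping spectra
\[
\map_{\Lambda}(K',W\langle i+1\rangle)\longrightarrow
\map_{\Lambda}(K',W\langle i\rangle)\longrightarrow
\map_{H}(K_{0},\gr^{i}W).
\]
The right-hand term is zero for $i\geq j$, and
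$\lim_{i}W\langle i\rangle=0$.  So
$\map_{\Lambda}(K',W\langle j\rangle)=0$.  For every $i$ the right-hand
term has $\pi_{0}=0$, since a map of $H$-modules is determined up to
homotopy by its effect on homotopy groups.  Descending induction on $i$
now gives $\pi_{0}\map_{\Lambda}(K',W)=0$, which is the claim.

It follows that $K\to W$ is null as a map of filtered spectra.  Hence
$K^{0}/K^{j}\to W^{0}/W^{j}=W^{0}$ is null.  As $K^{0}/K^{j}$ is the
fiber of the map $\phi$ in the statement, this gives the factorization.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:factor}]
Let $T=F(X)^{0}/F(X)^{pw+1}$, a spectrum with $G$-action.  By
Proposition~\ref{prop:extend} and~\eqref{eq:stretch}, the map
$\bS\to\bS/F^{w+1}$ factors through the composite
$\bS\to\bS^{tG}\to T^{tG}$.  The underlying spectrum of $T$ has a
finite filtration with quotients $H\sma(B_{k})_{+}$ for
$0\leq k\leq pw$.  By~\eqref{eq:dim}, its homotopy groups vanish above
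degree $2pw-2$.  The equivariant map $\bS\to T$ therefore factors
equivariantly through $\tau_{\leq 2pw-2}\bS$, and we apply $(-)^{tG}$
to this factorization.
\end{proof}

\section{Weight and Adams filtration}\label{sec:adams}

It remains to bound the weight of an element in terms of its stem.  We
do this by comparing $F$ with the Adams and Adams--Novikov towers.
Nothing in the comparison is equivariant.  Throughout the section we
write
\[
\kappa=2(p-1)/p\geq 1 .
\]

\begin{thm}\label{thm:weight}
Let $d>0$ and let $\alpha\in\pi_{d}\bS$ be nonzero.
\begin{enumerate}
\item If $\alpha$ has Adams filtration $s$, then its weight is at most
$d/\kappa+s$.
\item The weight of $\alpha$ is at most $d/\kappa+o(d)$, uniformly in
$\alpha$.
\end{enumerate}
\end{thm}

Both parts use the following tower.

\begin{cons}
Let $\Pi\to P$ be a map of graded $E_{1}$-algebras, where $\Pi$ is
concentrated in weights $\geq 0$ and $\Pi_{0}=\bS$.  Let $I$ be the
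fiber of the augmentation $\epsilon\colon\Pi\to\bS$, and let $C$ be the
desuspension of the positive weight part of $\bS\sma_{\Pi}\bS$.  For a
filtered right $\Pi$-module $M$, put $M_{0}=M$ and
$M_{m+1}=M_{m}\sma_{\Pi}I$.  The map $I\to\Pi$ induces maps
$M_{m+1}\to M_{m}$.
\end{cons}

\begin{prop}\label{prop:tower}\
\begin{enumerate}
\item The cofiber of $M_{m+1}\to M_{m}$ is
$(M\sma_{\Pi}\bS)\sma C^{\sma m}$.
\item Let $E$ be an $E_{\infty}$-ring such that $\chi$ and $\epsilon$
induce homotopic $E_{1}$-maps $\Pi^{\un}\to E$.  Then each map
$E\sma F^{0}_{m+1}\to E\sma F^{0}_{m}$ is null.
\end{enumerate}
\end{prop}

\begin{proof}
Call a module \term{trivial} if it is restricted along $\epsilon$.  The
left module $I\sma_{\Pi}\bS$ is the fiber of $\bS\to\bS\sma_{\Pi}\bS$.
This map is a section of the multiplication $\bS\sma_{\Pi}\bS\to\bS$,
which is a map restricted along $\epsilon$.  So $I\sma_{\Pi}\bS$ is the
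trivial module $C$.  It follows that $I\sma_{\Pi}T$ is the trivial
module $C\sma T$ whenever $T$ is trivial.  The cofiber in~(1) is
$M_{m}\sma_{\Pi}\bS$, and the formula follows by induction.

In the same way, if $T$ is a trivial right module, then so is
$T\sma_{\Pi}I$.  The map $T\sma_{\Pi}I\to T$ is null because
$T\to T\sma_{\Pi}\bS$ has a retraction.  The hypothesis of~(2) implies
that $E\sma F^{0}=E\sma\bS_{\chi}$ is a trivial right
$\Pi^{\un}$-module, so~(2) also follows by induction.
\end{proof}

We use two standard facts below.  First, a composite of $m$ maps that
become null after smashing with a ring spectrum $E$ lifts to the $m$th
stage of the $E$-Adams tower of its target.  Second, if $\Pi$ is the
free $E_{n+1}$-algebra on $T$, then $\bS\sma_{\Pi}\bS$ is the free
$E_{n}$-algebra on $\Sigma T$ \cite[\S5.2.2]{HA}.

\begin{proof}[Proof of Theorem~\ref{thm:weight}(1)]
Take $\Pi=P$ and $E=H$.  Then $F\sma_{P}\bS$ is $A(B)\simeq H$, placed
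in weight $0$.  The spectrum $\bS\sma_{P}\bS$ is the free
$E_{2}$-algebra on a class $y$ of degree $1$ and weight $1$.  The
generators in Theorem~\ref{thm:cohen}(2) have degree at least $\kappa$
times their weight, with the one exception of the exterior generator
$y$ when $p$ is odd.  A monomial of weight $k\geq 1$ therefore has
degree at least $\kappa(k-1)+1$.  So $C_{k}$ is
$\kappa(k-1)$-connective.

By Proposition~\ref{prop:tower}(1), the cofiber of
$F^{w}_{m+1}\to F^{w}_{m}$ is $\kappa(w-m)$-connective.  If
$d<\kappa(w-s)$, then every element of $\pi_{d}F^{w}$ lifts to
$\pi_{d}F^{w}_{s+1}$.  By Proposition~\ref{prop:tower}(2), its image in
$\pi_{d}\bS$ has Adams filtration at least $s+1$.  So $\alpha$ lifts to
$F^{w}$ only if $d\geq\kappa(w-s)$.
\end{proof}

The second part needs two further results.  The first is a consequence
of the nilpotence theorem.

\begin{thm}[Hopkins--Smith; see~\cite{HPS}]\label{thm:HS}
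For every $\delta>0$ there are $r$ and $b$ such that the Adams--Novikov
spectral sequence of $\bS$ has $E_{r}^{s,t}=0$ for
$s\geq\delta(t-s)+b$.
\end{thm}

\begin{thm}[Burklund~\cite{Burklund}]\label{thm:exponent}
For $d>0$, let $a(d)$ be the least positive integer such that
$p^{a(d)}\pi_{d}\bS=0$.  Then $a(d)=o(d)$.
\end{thm}

We need Theorem~\ref{thm:HS} in a form that is uniform over Moore
spectra.

\begin{prop}\label{prop:moore}
A nonzero element of $\pi_{d}(\bS/p^{a})$ has Adams--Novikov filtration
$o(d)$, uniformly in $a$ and in the element.
\end{prop}

\begin{proof}
Let $D_{s}$ be the $s$th stage of the $BP$-Adams tower of $\bS$, and
take $\delta$, $r$, $b$ as in Theorem~\ref{thm:HS}.  Let $U_{s}$ be the
image of $\pi_{d}D_{s+r-1}\to\pi_{d}D_{s}$.  The derived exact couple
shows that $U_{s+1}\to U_{s}$ is onto for $s\geq\delta d+b$.  Since
$D_{s}$ is $s$-connective, $U_{s}=0$ for large $s$, and so for all
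$s\geq\delta d+b$.  Applying this in degrees $d-1$ and $d$ shows that
\[
\pi_{d}(D_{s+2r}\sma\bS/p^{a})\longrightarrow
\pi_{d}(D_{s}\sma\bS/p^{a})
\]
is zero for $s\geq\delta d+b$.  The filtration in question is thus at
most $\delta d+b+2r$, and $\delta$ was arbitrary.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:weight}(2)]
The lowest reduced homology group of $B_{p}$ is in degree $2p-3$.  It
is spanned by $Q_{1}x$ for $p=2$ and by $\beta Q_{2}x$ for odd $p$.  By
the Hurewicz theorem this class comes from $\pi_{2p-3}P_{p}$.  Let
$\Pi$ be the free $E_{2}$-algebra on a class of degree $2p-3$ and
weight $p$, and let $\Pi\to P$ be the resulting $E_{2}$-map.  Because
$\pi_{2p-3}MU=0$, the maps $\chi$ and $\epsilon$ induce homotopic
$E_{2}$-maps $\Pi^{\un}\to MU$.  So Proposition~\ref{prop:tower}(2)
applies with $E=MU$.  The spectrum $\bS\sma_{\Pi}\bS$ is the free
$E_{1}$-algebra on a class of degree $2p-2$ and weight $p$, and so
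$C_{k}$ is $(\kappa k-1)$-connective.

By Theorem~\ref{thm:cohen}, the generators of $H_{*}\Pi$ map to
distinct generators of $H_{*}P$.  In the notation of that theorem they
map, for $p=2$, to those with $i=0$ other than $x$.  For odd $p$ they
map to those with $i=1$ other than $Q_{2}x$.  So $H_{*}P$ is free over
$H_{*}\Pi$, and $H_{*}(P\sma_{\Pi}\bS)$ has a basis of monomials in the
remaining generators.  Apart from $x$, each of these has degree at
least $\kappa$ times its weight.  Indeed, the degree minus $\kappa$
times the weight is
\begin{align*}
&2^{i+j}-2^{j}-1
  &&\text{for }Q_{1}^{j}Q_{2}^{i}x\quad(p=2,\ i\geq 1),\\
&2p^{i-1}-2
  &&\text{for }Q_{2}^{i}x\quad(p\text{ odd},\ i\geq 1),\\
&2p^{i+j-1}-2p^{j}-1-e
  &&\text{for }\beta^{e}Q_{1}^{j}\beta Q_{2}^{i}x
    \quad(p\text{ odd},\ i\geq 2,\ e\in\{0,1\}).
\end{align*}

Let $a=a(d)$.  Since $P$ is an $E_{2}$-algebra, multiplication by
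$x^{a}$ is a map of $P$-bimodules that raises weight by $a$.  Write
$P/x^{a}$ for its cofiber and put $M=F\sma_{P}P/x^{a}$.  In filtration
$0$, the map $F\to M$ is the reduction $\bS\to\bS/p^{a}$.  By the
previous paragraph, the weight $k$ part of $P/x^{a}\sma_{\Pi}\bS$ is
$\kappa(k-a)$-connective.  Since $P$ is connective, the $k$th stage of
\[
M\sma_{\Pi}\bS\simeq
\bS_{\chi}\sma_{P^{\un}}(P/x^{a}\sma_{\Pi}\bS)^{\fil}
\]
is $\kappa(k-a)$-connective as well.  By
Proposition~\ref{prop:tower}(1), the cofiber of
$M^{w}_{m+1}\to M^{w}_{m}$ is $(\kappa(w-a)-m)$-connective.

Suppose that $\alpha$ lifts to $F^{w}$, and let $\bar\alpha$ be its
image in $\pi_{d}(\bS/p^{a})$.  Then $\bar\alpha$ lifts to
$\pi_{d}M^{0}_{m}$ for every integer $m$ with
$0\leq m\leq\kappa(w-a)-d$.  The tower $M^{0}_{\bullet}$ is the cofiber
of a self-map of the tower $F^{0}_{\bullet}$, whose maps become null
after smashing with $MU$.  So each two-fold composite
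$M^{0}_{m+2}\to M^{0}_{m}$ becomes null after smashing with $MU$, and
hence also after smashing with its retract $BP$.  The Adams--Novikov
filtration of $\bar\alpha$ is therefore at least
\[
\bigl\lfloor(\kappa(w-a)-d)/2\bigr\rfloor .
\]
Our choice of $a$ makes $\bar\alpha$ nonzero.
Proposition~\ref{prop:moore} now gives $\kappa(w-a)-d\leq o(d)$, and
$a=o(d)$ by Theorem~\ref{thm:exponent}.
\end{proof}

The theorems of the introduction now follow.

\begin{proof}[Proof of Theorems~\ref{main:explicit}
and~\ref{main:asymptotic}]
By Theorem~\ref{thm:weight}(1), the weight $w$ of $\alpha$ is finite,
and so Corollary~\ref{cor:weight} gives $|R(\alpha)|\leq 2pw-2$.  We
have
\[
\frac{2p}{\kappa}=\frac{p^{2}}{p-1}=p+1+\frac{1}{p-1}.
\]
The two parts of Theorem~\ref{thm:weight} therefore give the first
inequality of Theorem~\ref{main:explicit} and
Theorem~\ref{main:asymptotic}.  The vanishing theorem of Adams and
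Liulevicius \cite[3.4.5]{Ravenel} says that the Adams $E_{2}$-term of
$\bS$ is zero in filtration $s$ and stem $d$ when $0<d<(2p-2)s-3$.
Thus $s\leq(d+3)/(2p-2)$, and
\[
\frac{p^{2}}{p-1}\,d+2ps-2
\leq\frac{p(p+1)}{p-1}\,d+\frac{3p}{p-1}-2
\leq\frac{p(p+1)}{p-1}\,d+4 .\qedhere
\]
\end{proof}

Using the second part of Proposition~\ref{prop:postnikov} in place of
the first gives the equivariant form of the result.

\begin{cor}\label{cor:equivariant}
Let $d>0$ and let $U$ be a real representation of $C_{p}$ with no
trivial summand and
\[
\dim U>\frac{p^{2}+1}{p-1}\,d+4 .
\]
Then every stable $C_{p}$-map $S^{d}\sma S^{U}\to S^{0}$ is $p$-locally
null on geometric fixed points.
\end{cor}

\begin{thebibliography}{99}

\bibitem{AGM}
J.~F. Adams, J.~H. Gunawardena, and H.~Miller,
\emph{The Segal conjecture for elementary abelian $p$-groups},
Topology \textbf{24} (1985).

\bibitem{AF1}
D.~Ayala and J.~Francis,
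\emph{Factorization homology of topological manifolds},
J. Topol. \textbf{8} (2015).

\bibitem{AF2}
D.~Ayala and J.~Francis,
\emph{Poincar\'e/Koszul duality},
Comm. Math. Phys. \textbf{365} (2019).

\bibitem{BW}
M.~Behrens and D.~Wilson,
\emph{A $C_{2}$-equivariant analog of Mahowald's Thom spectrum theorem},
Proc. Amer. Math. Soc. \textbf{146} (2018).

\bibitem{BCS}
A.~J. Blumberg, R.~L. Cohen, and C.~Schlichtkrull,
\emph{Topological Hochschild homology of Thom spectra and the free loop
space}, Geom. Topol. \textbf{14} (2010).

\bibitem{BHM}
A.~J. Blumberg, M.~A. Hill, and M.~A. Mandell,
\emph{Norms for compact Lie groups in equivariant stable homotopy
theory}, arXiv preprint, December 2022.

\bibitem{Bredon}
G.~E. Bredon,
\emph{Equivariant stable stems},
Bull. Amer. Math. Soc. \textbf{73} (1967).

\bibitem{Bruner}
R.~R. Bruner,
\emph{Some remarks on the root invariant},
Stable and unstable homotopy, Fields Inst. Commun. \textbf{19},
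Amer. Math. Soc., 1998.

\bibitem{BG}
R.~R. Bruner and J.~P.~C. Greenlees,
\emph{The Bredon--L\"offler conjecture},
Experiment. Math. \textbf{4} (1995).

\bibitem{Burklund}
R.~Burklund,
\emph{How big are the stable homotopy groups of spheres?},
arXiv preprint, 2022.

\bibitem{CLM}
F.~R. Cohen, T.~J. Lada, and J.~P. May,
\emph{The homology of iterated loop spaces},
Lecture Notes in Math. \textbf{533}, Springer, 1976.

\bibitem{GM}
J.~P.~C. Greenlees and J.~P. May,
\emph{Generalized Tate cohomology},
Mem. Amer. Math. Soc. \textbf{113} (1995), no.~543.

\bibitem{HW}
J.~Hahn and D.~Wilson,
\emph{Eilenberg--Mac\,Lane spectra as equivariant Thom spectra},
Geom. Topol. \textbf{24} (2020).

\bibitem{HPS}
M.~J. Hopkins, J.~H. Palmieri, and J.~H. Smith,
\emph{Vanishing lines in generalized Adams spectral sequences are
generic}, Geom. Topol. \textbf{3} (1999).

\bibitem{Jones}
J.~D.~S. Jones,
\emph{Root invariants and cup-$r$-products in stable homotopy theory},
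Bull. London Math. Soc. \textbf{17} (1985).

\bibitem{Landweber}
P.~S. Landweber,
\emph{On equivariant maps between spheres with involutions},
Ann. of Math. \textbf{89} (1969).

\bibitem{Lin}
W.~H. Lin,
\emph{On conjectures of Mahowald, Segal and Sullivan},
Math. Proc. Cambridge Philos. Soc. \textbf{87} (1980).

\bibitem{HA}
J.~Lurie, \emph{Higher algebra}, 2017.

\bibitem{Mahowald}
M.~Mahowald,
\emph{Ring spectra which are Thom complexes},
Duke Math. J. \textbf{46} (1979).

\bibitem{MR}
M.~Mahowald and D.~C. Ravenel,
\emph{The root invariant in homotopy theory},
Topology \textbf{32} (1993).

\bibitem{MRS}
M.~Mahowald, D.~C. Ravenel, and P.~Shick,
\emph{The triple loop space approach to the telescope conjecture},
Homotopy methods in algebraic topology, Contemp. Math. \textbf{271},
Amer. Math. Soc., 2001.

\bibitem{NS}
T.~Nikolaus and P.~Scholze,
\emph{On topological cyclic homology},
Acta Math. \textbf{221} (2018).

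\bibitem{Ravenel}
D.~C. Ravenel,
\emph{Complex cobordism and stable homotopy groups of spheres},
second edition, AMS Chelsea, 2004.

\end{thebibliography}

\end{document}
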